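\documentclass[11pt]{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Fix}{Fix}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\title{Engel groups satisfying no semigroup identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large $n$ there is an $n$-Engel group containing a free noncommutative subsemigroup. Thus in groups, unlike associative algebras, the Engel identity implies no semigroup identity. This answers a question of Shirshov. More generally, we characterize the torsion-free hyperbolic groups that are residually Engel, and show that the noncyclic ones are approximated by torsion-free bounded Engel groups with free subsemigroups. In particular, there are infinite simple $n$-Engel groups with property~(T).
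\end{abstract}

\maketitle

\section{Introduction and statement of results}

Mal'cev \cite{malcev} and Neumann and Taylor \cite{NT} discovered that nilpotence of a given class can be expressed by a \emph{semigroup identity}, that is, by an identity $w=w'$ between distinct words without inverses. In 1963 Shirshov \cite{shirshov} found semigroup identities defining the $2$-Engel and the $3$-Engel groups. He asked whether the $n$-Engel groups can be so defined for every $n$ (\cite[Problem 2.82]{kourovka}). Two weaker questions are recorded by Riley and Wilson in \cite{RW}, the second being attributed to Rhemtulla. Does an $n$-Engel group satisfy any semigroup identity at all? Can it contain a free noncommutative subsemigroup?

The known results favour the existence of an identity. Traustason \cite{traustason} found one for $n=4$, and Havas and Vaughan-Lee \cite{HV} later proved that $4$-Engel groups are locally nilpotent. Locally graded $n$-Engel groups satisfy a semigroup identity for every $n$, by theorems of Kim and Rhemtulla \cite{KimR} and Burns and Medvedev \cite{BM}. For an associative algebra over an infinite field, Riley and Wilson \cite{RW} proved that an Engel identity is equivalent to an identity of the circle semigroup; see \cite{finogenova} for arbitrary rings. In this article we show that groups behave differently.

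Put $[x,y]=xyx^{-1}y^{-1}$, $e_0(x,y)=x$ and $e_{k+1}(x,y)=[e_k(x,y),y]$. A group is \emph{$n$-Engel} if it satisfies $e_n=1$, and \emph{Engel} if each pair of its elements satisfies $e_n=1$ for some $n$.

\begin{theorem}\label{main}
For every sufficiently large $n$ there is a torsion-free $n$-Engel group containing a free subsemigroup of rank two. Consequently the $n$-Engel identity implies no semigroup identity.
\end{theorem}

Such a group is of course not locally nilpotent. Failure of local nilpotence would not by itself answer the questions above, since groups of finite exponent and their central extensions do satisfy semigroup identities.

Theorem~\ref{main} is a case of an Engel analogue of the theorem of Ivanov and Olshanskii \cite{IO} on periodic quotients of hyperbolic groups. Write $(g,h)\sim(g',h')$ if the two pairs are simultaneously conjugate. An \emph{Engel cycle} is a pair $(x,y)$ with $x\ne1$ such that $(e_k(x,y),y)\sim(x,y)$ for some $k\geq1$. In that case $x$ dies in every Engel quotient. This turns out to be the only obstruction.

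\begin{theorem}\label{hyperbolic}
Let $H$ be a noncyclic torsion-free hyperbolic group. The following are equivalent.
\begin{enumerate}
\item $H$ has no Engel cycle;
\item $H$ is residually Engel;
\item for each finite subset $S$ of $H$ there are an integer $n$ and an $n$-Engel quotient $G$ of $H$ such that $S$ injects into $G$, $G$ contains a free subsemigroup of rank two, roots in $G$ are unique, and all soluble subgroups of $G$ are abelian.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{kazhdan}
For every sufficiently large $n$ there is an infinite simple $n$-Engel group with Kazhdan's property \textup{(T)}. In particular, $n$-Engel groups need not be amenable.
\end{corollary}

The proof alternates small cancellation quotients with rescalings of a hyperbolic space. This scheme is due to Delzant and Gromov \cite{DG}, and was developed by Coulon \cite{C1,C2}, for the Burnside problem. A small cancellation approach to non-nilpotent Engel groups has been pursued by Juh\'asz and Rips; we use nothing from that work.

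Engel relators present two difficulties. First, they have very long pieces. We deal with this by replacing the usual cones with mapping telescopes, on which an Engel relation has an explicit negatively curved model (Section~\ref{single}). Second, they create large centralizers, so that the actions are not acylindrical. The condition (W) below takes the place of acylindricity. Positive words survive for a simple reason: the path of an Engel word repeatedly runs along a segment and then along a translate of it backwards, and a positive path never does.

\section{Actions on hyperbolic spaces}

We write $x^g=g^{-1}xg$. The \emph{Engel sequence} of a pair $(a,y)$ is
$$a_0=a,\qquad a_{k+1}=a_kya_k^{-1};$$
that of $(b,z)$ is denoted by $b_k$. If $a=xy$ then $a_k=e_k(x,y)y$, so the $n$-Engel identity reads $a_n=y$. If $a_k$ commutes with $y$, then $a_l=y$ for all $l>k$. A subgroup is \emph{isolated} if it contains all roots of its elements.

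\subsection{Conventions and quoted results}
Spaces are geodesic, actions are isometric, and graphs have edges of length one. The symbol $O(1)$ denotes a quantity bounded by an absolute constant, and $O_r(1)$ one bounded in terms of $r$ alone. These bounds never depend on the group, on the space, or on the parameters $\rho,m,K,n$ introduced later.

Put $\|g\|_p=d(p,gp)$, let $\tau(g)=\lim\|g^k\|_p/k$, and let
$$\lambda(a,y)=\inf_p\max\{\|a\|_p,\|y\|_p\}.$$
Note that $\lambda(a_{k+1},y)\le3\lambda(a_k,y)$ and $\tau(ay)\le2\lambda(a,y)$. An isometry is \emph{elliptic} if it has bounded orbits, and \emph{loxodromic} if $\tau>0$. A sequence $(x_i)$ is \emph{$B$-aligned} if the Gromov products satisfy $(x_i|x_k)_{x_j}\le B$ whenever $i\le j\le k$.

In a $\delta$-hyperbolic space, $\delta>0$, we freely use tree approximation, stability of quasigeodesics and the local-to-global principle for them (see \cite{BH,C1}). We also use the following standard consequences, in which $c_0$ is a large absolute constant. An \emph{axis} of a loxodromic isometry is a $(1,O(\delta))$-quasigeodesic joining its fixed points at infinity.

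\begin{itemize}
\item[(F1)] The set $\Min(g)=\{p:\|g\|_p\le\tau(g)+c_0\delta\}$ is nonempty and $O(\delta)$-quasiconvex, and
$$\|g\|_p=\tau(g)+2d(p,\Min(g))+O(\delta).$$
If $q$ is a projection of $p$ to $\Min(g)$, then $[p,gp]$ passes within $O(\delta)$ of $q$ and $gq$. An axis of $g$ lies within $O(\delta)$ of $\Min(g)$, and conversely if $\tau(g)\ge c_0\delta$. Also $\tau(g)=\max\{0,\|g^2\|_p-\|g\|_p\}+O(\delta)$.
\item[(F2)] If $x\in[p,q]$ then $\|g\|_x\le\max\{\|g\|_p,\|g\|_q\}+O(\delta)$. If also $d(p,x)\ge\|g\|_p$, then $\|g\|_x\le\|g\|_q+O(\delta)$.
\item[(F3)] Let $J$ be a subsegment of $[p,q]$ such that $gJ$ is at distance at least $c_0\delta$ from $[p,gp]\cup[q,gq]$. Then on $J$ the map $g$ agrees, up to $O(\delta)$, with a translation along $[p,q]$.
\item[(F4)] A group with bounded orbits has an orbit of diameter $O(\delta)$.
\end{itemize}

The \emph{overlap} of two $O(\delta)$-quasiconvex sets is the diameter of the intersection of their neighbourhoods of radius a fixed large multiple of $\delta$. A bound on the overlap bounds the intersections of larger neighbourhoods, and the projection of either set to the other.

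We shall need four deeper results.

\begin{itemize}
\item[(Q1)] \emph{Coning} (\cite[Proposition 2.6]{KR}). In a $\delta$-hyperbolic graph take a family of $C$-quasiconvex sets, and join any two vertices of the same set by an edge. The new graph is $O_{\delta,C}(1)$-hyperbolic. In it, old and new geodesics with the same ends are $O_{\delta,C}(1)$-Hausdorff close.

\item[(Q2)] \emph{Combination} (\cite{BF}; see also \cite{KS}). Consider a tree of uniformly hyperbolic spaces whose edge maps are uniform quasi-isometric embeddings. Suppose there is a function $h$ with this flaring property: if two $\kappa$-quasi-isometric sections over a reduced path of two edges are at distance $s\ge h(\kappa)$ in the middle vertex space, then they are at distance at least $3s/2$ in one of the end spaces. Then the total space is hyperbolic, with a constant depending only on these data.

\item[(Q3)] \emph{Small cancellation} (\cite[Theorem 5.1 and \S5.1]{C2}, \cite[\S5]{DGO}). Let $G$ act on a $\delta$-hyperbolic space. Take a $G$-invariant family of pairs $(Y,N_Y)$, where $Y$ is $\delta$-quasiconvex, $N_Y$ is normal in the stabilizer $G_Y$, and distinct members have overlap at most $\Delta$. Let $\widehat N$ be generated by all the $N_Y$. Given $R$, suppose that the nontrivial elements of the $N_Y$ have translation lengths sufficiently large in terms of $\delta,\Delta,R$. Then $\widehat N\cap G_Y=N_Y$, and each nontrivial element of $\widehat N$ moves every point by more than $R$.

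\item[(Q4)] \emph{Cartan--Hadamard} (\cite[Theorem A.1]{C1}). Let $\sigma>10^7\delta$. A length space is $300\delta$-hyperbolic if its balls of radius $\sigma$ are $\delta$-hyperbolic and its fundamental group is normally generated by loops of diameter less than $10^{-5}\sigma$.
\end{itemize}

The sources state (Q3) for a cone-off. The form above follows on thickening the sets $Y$ and rescaling, since coning does not increase distances.

\subsection{Tame actions}
We consider two conditions on a group.
\begin{itemize}
\item[(U)] If $g^k=h^k$ with $k\ge1$, then $g=h$.
\item[(W)] If $d_0,\dots,d_4$ commute pairwise, $(d_0,d_3)\sim(d_1,d_2)$ and $(d_1,d_3)\sim(d_2,d_4)$, then $d_1=d_2$.
\end{itemize}
Condition (U) implies that the group is torsion-free and that centralizers are isolated. Condition (W) can be rewritten as follows:
\begin{equation}\label{W2}
\begin{gathered}
\text{if }d,\ d^a,\ d^{ay},\ d^{aya^{-1}},\ d^{aya^{-1}y}\text{ commute pairwise,}\\
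\text{then $d$ commutes with }aya^{-1}.
\end{gathered}
\end{equation}
Taking $a=y=g$ gives:
\begin{equation}\label{W1}
\text{if }d,\ d^g,\ d^{g^2}\text{ commute pairwise, then }d^g=d.
\end{equation}

Let $G$ have two marked elements $u_1,u_2$ and act on a space $X$ with base point $o$. A \emph{positive word} is a possibly empty product of the $u_i$, and a \emph{positive geodesic} is a geodesic $[o,wo]$ with $w$ positive. The action is \emph{$A$-tame} if $X$ is $A$-hyperbolic and the following hold.
\begin{itemize}
\item[(T1)] If $g$ and $h$ move each of $p,q$ by at most $r$, and $d(p,q)>20r+A$, then $gh=hg$.
\item[(T2)] $\bigl|\,\|g^k\|_p-\|g\|_p-(k-1)\tau(g)\bigr|\le A$ for all $g$, $p$ and $k\ge1$.
\item[(T3)] $\|u_i\|_o\le A$, and $(o|ww'o)_{wo}\le A$ for all positive $w,w'$. If moreover some $g$ satisfies $d(go,w'o)\le r$ and $d(gwo,o)\le r$, then $\|w\|_o\le10r+A$.
\end{itemize}
Dividing the metric by $t$ replaces $A$ by $A/t$.

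By (T2), every element is elliptic or loxodromic, $\|g\|_p\le\|g^k\|_p+A$, and the orbit $(g^ip)$ is $(\|g\|_p-\tau(g)+O(A))$-aligned. No element interchanges two points at infinity, since its square would move a line joining them by a bounded amount.

By (T3), the points given by the prefixes of $w$ follow $[o,wo]$, in order, within $O(A)$. Passing to subwords, we see that the last part of (T3) bounds the length for which a translate of a positive geodesic can run \emph{backwards} alongside a positive geodesic.

To verify tameness we use three conditions with parameters $r$ and $B$.
\begin{itemize}
\item[(L1)] If $g$ and $h$ move each of $p,q$ by at most $r$, and $d(p,q)\ge B$, then $gh=hg$.
\item[(L2)] If $\|g\|_p\le r$, then $(g^ip)$ is $B$-aligned.
\item[(L3)] If $\|g^k\|_p\le r$ for some $k\ge1$, then $\|g\|_p\le B$.
\end{itemize}
We call an action \emph{uniform} if the space is $O(1)$-hyperbolic and, for every $r$, these conditions hold with $B=O_r(1)$. An $O(1)$-tame action is uniform.

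\begin{lemma}\label{local}
Let $G$ act on a $\delta$-hyperbolic space, let $r_0$ be a sufficiently large absolute multiple of $\delta$, and let $B\ge\delta$.
\begin{enumerate}
\item If \textup{(W)} holds and \textup{(L1)} holds for $r_0,B$, then \textup{(T1)} holds with $A=O(B)$.
\item If \textup{(L2)} and \textup{(L3)} hold for $r_0,B$, then \textup{(T2)} holds with $A=O(B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $g,h,p,q,r$ as in (T1), and put $c=[g,h]$. The elements $c,c^g,c^{g^2},c^h,c^{h^2}$ are words of length at most $8$ in $g,h$ with zero exponent sums. By (F3) they move by $O(\delta)$ each point of $[p,q]$ lying at least $10r+O(\delta)$ from the ends. So they commute by (L1), and $c$ commutes with $g$ and $h$ by \eqref{W1}. Now $h,h^g,h^{g^2}$ commute pairwise, and \eqref{W1} gives (i).

For (ii) it suffices, by (F1), to show that $\Min(g)$ and $\Min(g^k)$ are $O(B)$-Hausdorff close. If $\tau(g)\ge c_0\delta$, both are close to an axis. Otherwise the orbit of any $q\in\Min(g)$ is $B$-aligned, so $\|g^k\|_q\le k\tau(g)+2B$ and $q$ is close to $\Min(g^k)$. Conversely, let $p\in\Min(g^k)$. If $k\tau(g)<c_0\delta$ then $\|g\|_p\le B$ by (L3). If not, $p$ is close to an axis of $g$. In either case $p$ is close to $\Min(g)$.
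\end{proof}

\subsection{Growth of Engel sequences}
For an isometry $g$ of an $\mathbb R$-tree, let $C(g)$ be its fixed set or its axis. An isometry \emph{flips} a nondegenerate arc if it interchanges its ends.

\begin{lemma}\label{tree}
Let $b,z$ be isometries of an $\mathbb R$-tree with the same translation length $\tau$.
\begin{enumerate}
\item Suppose that $C(z)$ and $C(b)$ are disjoint, with bridge $\beta$. Then $\beta$ lies on the axis of $bz$, and $\tau(bz)=2\tau+2|\beta|$. The sets $C(z)$ and $C(b_1)$ are disjoint too. Their bridge consists of $\beta$, a segment of length $\tau$, and $b\beta$ traversed backwards.
\item Suppose that $\tau>0$ and that $C(z)\cap C(b)$ has finite length $\ell$. If $\ell<\tau$ then $C(z)\cap C(b_1)$ is empty. If $\ell>\tau$ it has length $\ell-\tau$.
\item Suppose that $\ell=\tau>0$, and write $C(z)\cap C(b)=[p,q]$ with $q=bp=z^\epsilon p$, $\epsilon=\pm1$. Then $J=C(z)\cap C(b_1)$ starts at $q$ and leads away from $p$. If $|J|\ge s\tau$ for an integer $s\ge1$, then $z$ and $b_1$ translate in opposite directions along $J$, and $z^{-(s+1)\epsilon}b$ flips $[z^{-s\epsilon}p,p]$.
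\end{enumerate}
\end{lemma}

\begin{proof}
We have $C(b_1)=bC(z)$. The description of the axis of $bz$ is standard. The rest of (i), and (ii), follow because the projection of $bC(z)$ to $C(b)$ is the image under $b$ of the projection of $C(z)$. (When $\tau=0$, note that $b$ fixes only the endpoint of $\beta$.)

In (iii) the same remark shows that $J$ starts at $q$ and leads away from $p$, while $b^{-1}J\subseteq C(z)$ starts at $p$ and leads away from $q$. Give $C(z)$ the coordinate with $p=0$ and $q=\tau$. Then $b$ sends $-t$ to $\tau+t$ for $0\le t\le|J|$, and the assertions follow.
\end{proof}

We transfer this to hyperbolic spaces through \emph{limit trees}. Take a sequence of $A$-tame actions of groups satisfying (W), with $A$ fixed. Choose base points, and divide the metrics by numbers $t_s\to\infty$. The ultralimit is an $\mathbb R$-tree. It carries an action of the subgroup $\mathbf G$ of the ultraproduct consisting of the sequences which move the base points by $O(t_s)$. The group $\mathbf G$ satisfies (W), and translation lengths pass to the limit by (F1). Conditions (T1) and (T2) hold with $A=0$. In particular, \emph{pointwise stabilizers of arcs are abelian, and no element flips an arc}.

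For the rest of this section $G$ satisfies (W) and has a $1$-tame action on~$X$.

\begin{lemma}\label{growth}
There is an absolute constant $L\ge1$ with the following property. If $a,y$ are conjugate, do not commute, and satisfy $\lambda(a,y)>L$, then $a_{25},y$ do not commute and $\lambda(a_{25},y)\ge2\lambda(a,y)$.
\end{lemma}

\begin{proof}
Otherwise take counterexamples with $t_s=\lambda(a,y)\to\infty$, based at points that almost realize $\lambda$. In the limit tree $\lambda(a,y)=1$. Put $\tau=\tau(y)$. Either $C(y),C(a)$ are disjoint and at distance $1-\tau$, or they meet and $\tau=1$. In the second case their intersection has length at most $20$, by (T1).

As there are no flips, Lemma~\ref{tree} shows in both cases that $C(y)$ and $C(a_{21})$ are disjoint. Their bridge $\beta_{21}$ satisfies $\tau+|\beta_{21}|\ge1$, and $\tau+|\beta_k|$ doubles at each later step. Hence $\tau(a_{25}y)\ge32$. Also $a_{25}$ and $y$ do not commute, since $C(a_{25})\cap C(y)=\emptyset$. Thus almost all of the supposed counterexamples satisfy the conclusion.
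\end{proof}

Fix this $L$. Let $X_1$ be the graph with vertex set $X$ in which $p,q$ are adjacent if $d(p,q)\le1$, or if $q=g^ip$ for some $g$ with $\|g\|_p\le L+c_0$. Every $g$ with $\tau_X(g)\le L$ is elliptic on $X_1$.

\begin{lemma}\label{coning}
\begin{enumerate}
\item The action on $X_1$ is $O(1)$-tame.
\item For each $C$ there is an integer $k(C)$, depending only on $C$, such that $\lambda_{X_1}(a_{k(C)},y)>C$ whenever $a,y$ are conjugate, do not commute, and satisfy $\lambda_X(a,y)>L$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits being coned are $O(1)$-quasiconvex by (T2). By (Q1), $X_1$ is $O(1)$-hyperbolic and $X$-geodesics are $O(1)$-close in $X_1$ to $X_1$-geodesics. Thus $O(1)$-aligned sequences of $X$ are $O(1)$-aligned in $X_1$. We check that the action is uniform, and then apply Lemma~\ref{local}.

Suppose $g^k$ moves $p$ by at most $r$ in $X_1$. Let $q$ be a projection of $p$ to $\Min_X(g^k)$. By (T2) the orbit $(g^iq)$ is $O(1)$-aligned in $X$, and by (F1) the $X$-geodesic $[p,g^kp]$ passes close to $q$ and $gq$. Both points are therefore within $r+O(1)$ of $p$ in $X_1$. This gives (L3), and for $k=1$ it gives (L2).

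Suppose $g,h$ move $p,q$ by at most $r$ in $X_1$. Remove from the $X$-geodesic $[p,q]$ end portions of $X_1$-diameter $O_r(1)$, leaving a segment $J$ to which (F3) applies in $X$. Let $t$ be the maximum of $1$ and the lengths of the two resulting translations. By (F2) in $X_1$, the elements $g,h$ move the points of $J$ by $O_r(1)$ in $X_1$. Hence every subsegment of $J$ of length $t$ has $X_1$-diameter $O_r(1)$. If $d_{X_1}(p,q)$ is large in terms of $r$, then $|J|/t$ is so large that (T1) in $X$ gives $gh=hg$. This is (L1).

Finally, suppose the last part of (T3) fails in $X_1$ for a large $A$. Then a long part of the $X$-geodesic $g[o,wo]$ is far from the $X$-geodesics $[go,w'o]$ and $[gwo,o]$. That part runs backwards alongside $[o,w'o]$ in $X$, contrary to (T3) in $X$. This proves (i).

For (ii), Lemma~\ref{growth} allows us to assume that $\lambda_X(a,y)$ is as large as we please in terms of $C$. Put $C'=4(C+2)$ and fix $k$ with $2^{k-22}>2C'$. Suppose there are examples with $\lambda_X(a,y)\to\infty$ and $\lambda_{X_1}(a_k,y)\le C$, and form the limit tree of the previous proof. The bridge $\beta_k$ contains $2^{k-22}$ nonoverlapping translates of $\beta_{22}$. Each of these contains an arc and a backwards translate of that arc.

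Let $g=a_ky$. Some vertex $x$ is joined to $g^2x$ by at most $C'$ edges of $X_1$. After moving $x$ by a power of $g$, we may assume that the limit of the $X$-geodesics $[x,g^2x]$ contains $\beta_k$. So $\beta_k$ is covered by at most $C'$ limits of $X$-geodesics whose ends are adjacent in $X_1$. One of these contains a whole translate of $\beta_{22}$, and so contains an arc $\beta$ and a backwards translate $h\beta$.

The geodesics in question have the form $[x',f^ix']$ with $\|f\|_{x'}\le L+c_0$. By (T2), $f$ is loxodromic on $X$, and the geodesic follows its axis and is moved by $O(1)$. In the limit both $f$ and $hfh^{-1}$ fix $h\beta$, so they commute. Therefore, in almost all of the examples, $h$ preserves the pair of ends of the axis of $f$. As it reverses the direction of a long segment, it interchanges these ends. This contradicts (T2).
\end{proof}

\section{A single Engel relation}\label{single}

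A \emph{datum} consists of torsion-free abelian groups $V,V_0$ with a common isolated subgroup $D$, and elements $y\in V\setminus D$ and $a\in V_0\setminus D$. In $\Gamma=V*_DV_0$ put
$$V_{i+1}=a_iVa_i^{-1},\qquad\Gamma_i=\langle V,V_i\rangle,$$
so that $a_i\in V_i\setminus D$. By induction and ping-pong, $\Gamma_i=V*_DV_i$. Let $T_i$ be its Bass--Serre tree. The base edge $f_i$ joins a \emph{white} vertex, fixed by $V$, to a \emph{black} vertex, fixed by $V_i$. The tree $T_{i+1}$ embeds equivariantly in $T_i$, with distances doubled, by $f_{i+1}=f_i\cup a_if_i$.

Since $a_i^2\notin D$, the stabilizer in $\Gamma_i$ of the set $f_i\cup a_if_i$ is $D$. Hence translates of $T_{i+1}$ belonging to different cosets of $\Gamma_{i+1}$ in $\Gamma_i$ cannot share two edges at a black vertex. Their intersection therefore has diameter at most $2$.

Fix $m\ge1$. The \emph{telescope} $\Theta$ is the following $\Gamma$-graph. Take a copy of $T_i$ for each coset in $\Gamma/\Gamma_i$, $0\le i\le m$. For $i<m$, join each vertex of $gT_{i+1}$ by a vertical edge to its image in $gT_i$. Let $N$ be the normal closure of $[V,V_m]$ in $\Gamma$, and put
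$$E=\Gamma/N,\qquad M=\Theta/N,\qquad Q=\Gamma_m^{\mathrm{ab}}.$$
In $E$ the element $a_m$ commutes with $y$. We shall often use the following observation:
\begin{equation}\label{ab}
V\cup V_0,\text{ and each conjugate of $V$ or $V_0$, injects into }\Gamma^{\mathrm{ab}}=E^{\mathrm{ab}}.
\end{equation}

The group $E$ can also be built from the top down. Put $E_m=Q$. Let $E_i'$ be the HNN extension of $E_{i+1}$ with stable letter $a_i$ conjugating $V$ to $V_{i+1}$ as in $\Gamma$, and let
$$E_i=E_i'*_{\langle a_i\rangle\times D}V_i.$$
Tietze transformations show that $E_i$ is the quotient of $\Gamma_i$ by the normal closure of $[V,V_m]$. Thus
\begin{equation}\label{chain}
E=E_0>E_0'>E_1>\dots>E_{m-1}'>E_m=Q.
\end{equation}
In particular $N\cap\Gamma_m=[\Gamma_m,\Gamma_m]$, and the image of $T_m$ in $M$ is a complete bipartite graph. Let $\omega$ be one of its vertices; $Q$ moves $\omega$ by at most $2$.

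\begin{proposition}\label{model}
The following hold, with constants independent of the datum and, except in \textup{(iv)}, of $m$.
\begin{enumerate}
\item The action of $E$ on $M$ is uniform, and $E$ satisfies \textup{(U)}.
\item Every subgroup of $E$ with bounded orbits is conjugate into $Q$ or $V_0$. Let $c\in Q\setminus(V\cup V_m)$. If $g\in E$ and $c^g\in Q$, then $g\in Q$. If $\|c\|_x\le r$, then $d(x,\omega)=O_r(1)$.
\item The least translation length on $T_0$ of a nontrivial element of $N$ tends to infinity with $m$, uniformly in the datum.
\item For each $C$ there is $K_1=K_1(m,C)$ such that, if $b,z\in E$ and $\lambda_M(b_k,z)\le C$ for $0\le k\le K_1$, then $b_{K_1}=z$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A negatively curved complex.} Each edge of a copy of $T_{i+1}$ bounds a pentagon in $\Theta$, together with two vertical edges and two edges of a copy of $T_i$. Fill these pentagons. Then collapse each copy of $T_m$ to a point, called an \emph{apex}, so that the highest pentagons become quadrilaterals. The resulting complex is simply connected, being a tree of contractible spaces. Let $P$ be its quotient by $N$. Since $N$ is generated by elements fixing apices, $P$ is simply connected \cite{armstrong}. By \eqref{ab}, $N$ acts freely away from the apices.

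Give all nonvertical edges length $1$. The Euclidean pentagon with vertices
$$(0,0),\quad(1,0),\quad(1,2/\sqrt3),\quad(0,2/\sqrt3),\quad(-1/2,\sqrt3/2)$$
has angles $2\pi/3,\pi/2,\pi/2,5\pi/6,\pi/2$. Use the origin as the middle of the lower side, and the angle $5\pi/6$ at the black end of the upper side. In curvature $-\kappa$, with $\kappa>0$ small, there is a nearby pentagon with the same three unit sides and the same angles, except that $5\pi/6$ changes slightly. To construct it, erect perpendiculars at the ends of the lower side, and drop a perpendicular of length $1$ from one to the other. For the quadrilaterals take right angles at the apex and at the ends of the lower side; the remaining angle is close to $\pi/2$. Fix such a $\kappa$ once and for all.

The link of a white vertex is complete bipartite: each nonvertical edge is joined to the two upward edges, and to the downward edge if there is one. The link of an apex in $P$ is complete bipartite too. All angles at these vertices are $\pi/2$. At a black vertex of $T_i$ the middle corners form disjoint lines in the link, since $a_i$ has infinite order modulo $D$. Any circuit must therefore pass through the downward edge, and its length is at least approximately $2(5\pi/6)+\pi/2>2\pi$. By the link condition \cite[II.5]{BH}, $P$ is a complete CAT$(-\kappa)$ space. Only two shapes of cell occur, so $P$ and $M$ are equivariantly quasi-isometric with absolute constants. We may work in $P$.

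\emph{Proof of \textup{(i)}.} The stabilizer of an apex is conjugate to $Q$, and that of any other point to $V$, $V_0$ or $D$. The stabilizer of a cell fixes it pointwise and is isolated in the stabilizer of each face. Fixed sets are connected, and a root of an elliptic element has a fixed point. Hence $\Fix(g^k)=\Fix(g)$ for $k\ge1$. In particular, $V$ and all the $V_i$ are isolated in $E$.

There is an absolute $\eta>0$ such that each ball of radius $\eta$ lies in an open star of the barycentric subdivision. Distinct vertices of that subdivision in the same orbit have disjoint open stars. So if $\|g\|_x<\eta$, then $g$ fixes a point within $O(1)$ of $x$. By convexity of displacement, an elliptic $g$ with $\|g\|_x\le r$ fixes a point within $O_r(1)$ of $x$. Every other element has an axis and translation length at least $\eta$, so a point which it moves by at most $r$ is within $O_r(1)$ of its axis. These facts give (L2) and (L3).

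Suppose $g,h$ move the ends of a long geodesic by at most $r$. On its middle part they agree with translations, up to an error that tends to zero as the length grows. For a length large in terms of $r$, the commutator $[g,h]$ thus fixes two distinct points. It then fixes a point other than an apex, and is trivial by \eqref{ab}. This is (L1).

If $g^k=h^k$, then $g,h$ share a fixed point or an axis, so they commute. Then $g^{-1}h$ has finite order and fixes a point, so it is trivial. This proves (U).

\emph{Proof of \textup{(ii)} and \textup{(iii)}.} A group with bounded orbits fixes a point of $P$, and $c$ fixes only the apex of $Q$. This gives (ii). If an element of $N$ moves a vertex $x$ of $T_0$ by less than a small absolute multiple of $m$, then a geodesic from $x$ to its image avoids the apices. It projects to a local geodesic of $P$ with equal ends, which must be constant. This gives (iii).

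\emph{Proof of \textup{(iv)}.} Suppose that $b_k,z$ lie in $E_i$ or $E_i'$, where $i<m$. Let $S$ be the Bass--Serre tree of the splitting used to define that group. We claim that, for some $l$ with $k<l\le k+8$, the elements $b_l,z$ commute, or fix a common vertex of $S$, or have disjoint sets $C(b_l),C(z)$.

This is clear if $z$ is elliptic. Suppose that $\tau=\tau_S(z)>0$ and that the claim fails. Let $\ell_l$ be the length of $C(b_l)\cap C(z)$. If $\ell_l>2\tau$, then a commutator of $b_l^{\pm1}$ and $z^{\pm1}$ fixes an edge, and so is trivial by \eqref{ab}. Hence Lemma~\ref{tree} gives $\ell_l\in\{\tau,2\tau\}$ for $k<l\le k+6$, and $\ell_{l_0}=\tau$ for some $l_0\in\{k+1,k+2\}$. By part (iii) of that lemma, some element flips an arc of length $\ell_{l_0+1}$.

In the tree of $E_i'$ there are no flips, because the edge groups are isolated. In the tree of $E_i$, an element fixes every vertex of type $V_i$ that its square fixes. So a flipped arc is centred at such a vertex and has length less than $4$. Translation lengths in this tree are even. It follows that we are in the tree of $E_i$ and, repeating the argument, that
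$$\tau=2=\ell_{l_0+1}=\ell_{l_0+2}=\ell_{l_0+3}.$$
Put $g=b_{l_0+1}$ and $g'=gzg^{-1}$. Lemma~\ref{tree}(iii) applies to both with $\epsilon=-1$. It shows that $z^2g$ and $z(z^2g')z^{-1}$ flip the same arc, so they lie in the same conjugate of $V_i$. They have the same image in $E^{\mathrm{ab}}$, and are therefore equal. This says that $gzg=zgz$. Hence $(gz)^3=(zg)^3$, and $gz=zg$ by (U). This contradiction proves the claim.

If $b_l,z$ fix a vertex, then they commute or are conjugate into the next group of \eqref{chain}. So, after conjugation, for some $l\le16m$ either $b_l$ commutes with $z$, or $C(b_l)\cap C(z)=\emptyset$ in the tree $S$ of some $E_i$ or $E_i'$. It remains to show that in the second case $\tau_P(b_{l+s}z)\to\infty$ as $s\to\infty$, at a rate depending only on $m$.

Orient the edges of $S$ invariantly. By Lemma~\ref{tree}(i), the bridge from $C(z)$ to $C(b_{l+s})$ changes direction at least $2^s-1$ times. Let $|g|$ denote word length in $E_i$ over the alphabet $V\cup V_i$. If $g\in E_i'$, a shortest word for $g$ has its letters in $V\cup\langle a_i\rangle D$. Indeed, otherwise the normal form theorem would let us merge two letters of $V_i$ with the subword between them. So in either tree each letter moves the base vertex $x$ along at most two directed paths, and $[x,gx]$ changes direction at most $2|g|$ times. Consequently the stable word length of $b_{l+s}z$ is at least $(2^s-1)/2$.

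Let $P_i$ be the complex constructed from $(V,V_i,D,y,a_i)$ and $m-i$. The natural map $P_i\to P$ is a local isometry, since its image in a link omits at most the downward edge, where all angles are at least $\pi/2$. It is therefore an isometric embedding \cite[II.4.14]{BH}. The bottom of $P_i$ is the coset graph of $E_i$ with respect to $V$ and $V_i$. Projecting vertically to it shows that stable word length is at most $O_m(1)$ times $\tau_P$. Since $\tau(b_kz)\le2\lambda(b_k,z)$, this proves (iv).
\end{proof}

\section{The inductive step}

Call an action of $G$ \emph{$(K,n)$-admissible} if it is $1$-tame, $G$ satisfies (U) and (W), distinct positive words represent distinct elements of $G$, and the following holds.
\begin{itemize}
\item[(E)] If $b,z\in G$ and $\lambda(b_k,z)\le L$ for $1\le k\le K$, then $b_n=z$.
\end{itemize}

\begin{proposition}\label{step}
There are absolute positive integers $K_0,n_1$ with the following property. Let $K\ge K_0$ and $n=K+n_1$, and let $G$ have a $(K,n)$-admissible action on $(X,o)$. Then some quotient $\bar G$, marked by the images of $u_1,u_2$, has a $(K,n)$-admissible action on a space $(X',o')$ such that
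$$\|\bar g\|_{o'}\le(\|g\|_o+1)/4\qquad(g\in G).$$
Moreover, no nontrivial $g$ with $\|g\|_o\le1$ dies in $\bar G$.
\end{proposition}

The proof occupies this section. We choose constants $\Lambda,\rho,m,K_0$ in that order, each large in terms of the earlier ones. Let $X_1$ be as in Lemma~\ref{coning}.

\subsection{The choice of relations}
In this subsection we work in $X_1$, and the bounds $O(1)$ are independent of $\Lambda$. A pair $(a,y)$ is \emph{critical} if $a,y$ are conjugate and elliptic, and $\Lambda\le\lambda(a,y)\le3\Lambda$.

For such a pair, choose an almost shortest segment $[p,p_0]$ from $\Min(y)$ to $\Min(a)$, with vertices as ends. Its length is $\lambda(a,y)+O(1)$. Put $p_{k+1}=a_kp$ and $f_k=[p,p_k]$. By (F1) and tree approximation, the following hold up to $O(1)$ for $k\le20$: the segment $f_k$ is a shortest one from $\Min(y)$ to $\Min(a_k)$, and $f_{k+1}$ is $f_k$ followed by $a_kf_k$ backwards.

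Let $D$ be the centralizer of $\{a_1,y\}$. It preserves $\Min(y)$ and $\Min(a_1)$, so it moves $p$ and $p_1$ by $O(1)$. Thus $D$ is abelian by (T1), and $y\notin D$. Let $V$ be the set of roots of elements of $\langle y\rangle D$. By (U), both $D$ and $V$ are isolated abelian subgroups.

Let $v\in V$, say $v^i=y^jd$ with $i\ge1$ and $d\in D$. Then $\|v\|_p=O(1)$ by (T2). If $v\notin D$ then $j\ne0$, and (T2) gives
$$\|v\|_{p_1}=\|y\|_{p_1}+O(1)=2d(p,p_1)+O(1).$$
For $2\le k\le20$ put
$$V^{(k)}=a_{k-1}Va_{k-1}^{-1},\qquad H_k=\langle V,V^{(k)}\rangle,\qquad Y_k=H_kf_k.$$
The last estimate says that consecutive translates of $f_k$ in $Y_k$ meet with Gromov product $O(1)$. So for large $\Lambda$ we have $H_k=V*_DV^{(k)}$, and $Y_k$ is an $O(1)$-quasiconvex, quasi-isometrically embedded copy of its Bass--Serre tree, with edges of length $|f_k|$. We call $Y=Y_{20}$ the \emph{tree of the pair}. Its \emph{datum} is $(V,V^{(20)},D,y,a_{20})$, with group $\Gamma=H_{20}$. Put $\Delta=7\cdot2^{20}\Lambda$.

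\begin{lemma}\label{overlap}
The following hold for all sufficiently large $\Lambda$. Let $(a,y)$ and $(a',y')$ be critical pairs with trees $Y$ and $Y'$.
\begin{enumerate}
\item If $Y$ and $gY$ have overlap greater than $\Delta$, then $g\in\Gamma$.
\item If $Y$ and $Y'$ have overlap greater than $\Delta$, then after conjugating $(a',y')$ we have $y'\in yD$ and $a_i'\in a_7D$ for some $i\in\{6,7,8\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose there are counterexamples with $\Lambda\to\infty$. Conjugating each pair within its own group $\Gamma$, or changing $g$ within $\Gamma g\Gamma$, we may assume that the overlap begins near the base edges. Pass to the limit tree with $t_s=\Lambda$. Keep the same notation, with $D,V,V^{(k)}$ now denoting ultraproducts and $H_k=\langle V,V^{(k)}\rangle$. All the approximate descriptions above become exact. We have $|f_k|=2^k\ell$ and $|f'_k|=2^k\ell'$, where $1\le\ell,\ell'\le3$, and $Y_{k+1}\subseteq Y_k$. It suffices to prove the conclusions in $\mathbf G$.

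\emph{For $k\ge4$, the pointwise stabilizer of $f_k$ is $D$.} The segment $f_3$ begins with the translates of $f_0$ by $1,a,ay,aya^{-1},aya^{-1}y$. If $d$ fixes $f_3$, the five corresponding conjugates of $d$ fix $f_0$, and so commute. By \eqref{W2}, $d$ commutes with $a_1$. If $d$ fixes $f_4$, the same argument for $(a_1,y)$ shows that it commutes with $a_2$, and hence with $y$. So $d\in D$.

\emph{If $k\ge4$ and $Y_k\cap gY_k$ contains an arc of length $2|f_k|$, then $g\in H_k$.} Such an arc contains an edge $f$ of $Y_k$. Orient all edges as translates of $f_k$, and suppose that a vertex of $gY_k$ is interior to $f$. The two edges of $gY_k$ leaving it along $f$ both begin there or both end there. In the first case let $f^*$ be the one covering an initial segment of $f$; in the second, the one covering a terminal segment. An element carrying $f$ to $f^*$ flips that segment, which is impossible. So $f$ is an edge of $gY_k$, and for the same reason its two orientations agree. Thus some element of $H_kgH_k$ fixes $f_k$, and $g\in H_k$. Taking $k=20$ proves (i).

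In (ii), the intersection contains an edge of each tree. After conjugating $(a',y')$, assume that $f'_{20}\subseteq Y$. Let $4\le k\le9$ and $i=k+3$, so that $|f_i'|\ge2|f_k|$. Both $f_i'$ and $a_i'f_i'$ lie in $Y_k$, whence $a_i'\in H_k$. Likewise $a'_{i+1}\in H_k$, and so $y'\in H_k$. The elements $y'$ and $a_i'$ fix the respective ends $p'$ and $p_i'$ of $f'_i$. They are not in $D$, which fixes all of $Y_k$. So these ends are vertices of $Y_k$.

For $k=4$ this shows that $8\ell'/\ell$ is an integer. By symmetry so is $8\ell/\ell'$, and therefore $\ell'/\ell\in\{\frac12,1,2\}$. For $k=9$ it shows that $p'\in H_8p$. Conjugating by an element of $H_8$, we may assume that $f'_{20}$ begins with $f_8$. Then for some $i\in\{6,7,8\}$ we have
$$f'_{i+1}=f_8,\qquad f_i'=f_7,\qquad f'_{i-1}=f_6.$$
Now $a_i'$ and $a_7$ agree on $f_7$, so $a_i'\in a_7D$. Similarly $a'_{i-1}\in a_6D$. Hence $y'=(a'_{i-1})^{-1}a_i'a'_{i-1}\in yD$.
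\end{proof}

Of two consecutive edges along a path in a tree $Y$, the second is a backwards translate of the first. So, by (T3), for large $\Lambda$ no positive geodesic follows $Y$ for two whole edges. Fix $\Lambda>L+2$ with this property and with that of Lemma~\ref{overlap}. From now on $\Lambda$ and $\Delta$ count as absolute constants.

By Zorn's lemma, choose a maximal set of critical pairs such that any translates of the trees of two different members have overlap at most $\Delta$. Let $\mathcal Y$ be the set of all translates of their trees. By Lemma~\ref{overlap}(i), distinct members of $\mathcal Y$ have overlap at most $\Delta$, and the stabilizer of a chosen tree is its group $\Gamma$. Let $\widehat N$ be the normal closure in $G$ of the subgroups $N$ associated in Section~\ref{single} with the chosen data and with $m$. Put $\bar G=G/\widehat N$.

For a chosen pair, $a_{20+m}$ commutes with $y$ in $\bar G$. In the situation of Lemma~\ref{overlap}(ii) we have $a'_{i+s}\in a_{7+s}D$ for all $s\ge0$. By maximality it follows that
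\begin{equation}\label{critical}
a_{m+22}=y\ \text{ in $\bar G$, for every critical pair }(a,y).
\end{equation}

\subsection{Attaching the telescopes}
Form a $G$-graph $\dot X$ by attaching to $X_1$ one copy of the telescope for each $Y\in\mathcal Y$. For a chosen pair, join the base vertices of $T_0$ by edges to the points of the bounded sets $Vp$ and $V^{(20)}p_{20}$, respectively, and extend equivariantly.

The \emph{layers} of $\dot X$ are $X_1$, at height $0$, and the copies of $T_i$, at height $i+1$. Each layer other than $X_1$ projects to a \emph{parent} just below it. These projections are uniform quasi-isometric embeddings which at least double distances. Two layers with the same parent have images with overlap $O(1)$. The graph $\dot X$ is equivariantly quasi-isometric to $X_1$, with constants depending on $m$. Projecting a short path downwards gives the following fact, where $r$ is an integer.
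\begin{itemize}
\item[(P)] Let $Z$ be the layer $r+1$ steps below a vertex $x$, or $X_1$ if there is no such layer. If $\|g\|_x\le r$, then $g$ stabilizes $Z$ and moves the projection of $x$ by $O_r(1)$ in the metric of $Z$.
\end{itemize}

\begin{lemma}\label{attached}
The action of $G$ on $\dot X$ is uniform. For positive words $w,w'$, every $X_1$-geodesic $[wo,w'o]$ is an $O(1)$-quasigeodesic of $\dot X$.
\end{lemma}

\begin{proof}
The graph $\dot X$ is a tree of spaces whose vertex spaces are the layers. Consider two sections over a path of two edges. If both end layers are children of the middle one, the distance in the middle is bounded, because the overlap is. Otherwise one end layer is the parent, where the distance doubles up to a bounded error. By (Q2), $\dot X$ is $O(1)$-hyperbolic.

The stabilizer of each layer acts uniformly on it. For $X_1$ this is Lemma~\ref{coning}. For $T_i$ it follows from $\Fix(g^k)=\Fix(g)$ and from \eqref{ab}, which shows that a commutator fixing an edge is trivial.

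These stabilizers are isolated in $G$. Indeed, let $g^k\in\Gamma_i$. If $g^k$ fixes a vertex of $T_i$, use the fact that $V$ and $V_i$ are isolated in $G$. Otherwise $g$ coarsely preserves the axis of $g^k$ in $X_1$, so $Y$ and $gY$ have infinite overlap and $g\in\Gamma_0$. If $i\geq1$, then $T_1$ and $gT_1$ share a line in $T_0$, so $g\in\Gamma_1$, and so on. Condition (L3) now follows from (P) and (L3) in a layer.

Next suppose that the elements of a set $S$ move two vertices $x,x'$ by at most $r$. We claim that $S$ stabilizes a layer $Z$ such that one of the following holds.
\begin{itemize}
\item[(a)] $Z$ is a tree on which each element of $S$ is elliptic.
\item[(b)] $Z$ contains points within $O_r(1)$ of $x$ and of $x'$ which $S$ moves by $O_r(1)$ in $Z$.
\end{itemize}
By (F2), $S$ moves all points of $[x,x']$ by at most $r+O(1)$. Apply (P) at a lowest and at a highest vertex of this geodesic, obtaining layers $Z_1$ and $Z_2$, with $Z_2$ some $s\geq0$ steps above $Z_1$. If $s>0$, an element loxodromic on $Z_2$ has translation length at least $2^s$ on $Z_1$. So if $s$ is large in terms of $r$, then (a) holds for $Z_2$. Otherwise (b) holds for $Z_1$.

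For (L1), take $S=\{g,h,gh\}$. In case (a) the elements $g,h$ fix a common vertex, so they commute. In case (b) use (L1) in $Z$.

For (L2), let $\|g\|_x\le r$. If $g$ is elliptic on the layer given by (P), the orbit of $x$ has diameter $O_r(1)$. Otherwise $g$ is loxodromic on $X_1$, and hence on $\dot X$. Take $x'$ on its axis in $\dot X$, and $S=\{g\}$. Case (b) must hold. In $Z$, the orbits of the two points obtained are both $O_r(1)$-Hausdorff close to an axis. So $x'$ is within $O_r(1)$ of the orbit of $x$, and this orbit is $O_r(1)$-aligned.

Finally, $\sigma=[wo,w'o]$ lies close to the union of two positive geodesics. By the choice of $\Lambda$ it has overlap $O(1)$ with every $Y\in\mathcal Y$. Project $\dot X$ vertically to $X_1$, and then to $\sigma$. Each telescope goes to a set of diameter $O(1)$, so this is a coarsely Lipschitz retraction with absolute constants. Hence $\sigma$ is an $O(1)$-quasigeodesic.
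\end{proof}

\subsection{The quotient space}
Put $\bar X=\dot X/\widehat N$. Let $\rho$ be a large integer. Call a vertex \emph{low} if its height is at most $10\rho$, and \emph{high} if its height is at least $5\rho$. By Proposition~\ref{model}(iii), (Q3) and (P), we can choose $m>20\rho$ so that $\widehat N\cap\Gamma=N$ for each chosen datum, and so that nontrivial elements of $\widehat N$ move all vertices of height at most $20\rho$ by more than $100\rho$. Thus the groups $E$ embed in $\bar G$, and $\bar X$ is $X_1/\widehat N$ with copies of the graphs $M$ attached.

Each vertex $\bar x$ of $\bar X$ has a \emph{chart}. If $\bar x$ is low, this is the action of $G$ on $\dot X$, centred at a lift of $\bar x$. If $\bar x$ is high, it is the action of the appropriate conjugate of $E$ on the copy of $M$ containing $\bar x$. In either case the balls of radius $\rho$ in the chart and in $\bar X$ are isometric. Each element of $\bar G$ moving $\bar x$ by at most $\rho$ has a unique \emph{short lift} to the chart group, which moves the centre by the same amount. By uniqueness, short lifting respects products of two elements that move $\bar x$ by at most $\rho/2$. All charts are uniform, by Proposition~\ref{model} and Lemma~\ref{attached}.

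The fundamental group of $\dot X$ is normally generated by loops of length $O(1)$. The group $\widehat N$ is generated by conjugates of commutators $[v,v']$ with $v\in V$ and $v'\in V_m$, and each of these moves some vertex by at most $4$. So the fundamental group of $\bar X$ is also normally generated by loops of length $O(1)$. By (Q4), for large $\rho$ the graph $\bar X$ is $O(1)$-hyperbolic.

\begin{lemma}\label{quotient}
If $\rho$ is large in terms of $r$, then \textup{(L1)--(L3)} hold in $\bar X$ with $B=O_r(1)$. In particular, for large $\rho$, \textup{(T2)} holds with $A=O(1)$.
\end{lemma}

\begin{proof}
For (L1), use (F2) to pass to a subsegment of length $O_r(1)$, and apply (L1) in a chart.

For (L2), let $\|g\|_x\le r$. If the short lift of $g$ is elliptic, the orbit of $x$ has diameter $O_r(1)$. Otherwise choose $B'$ large in terms of $r$, and let $s$ be least such that the $s$th power of the lift moves the centre by at least $B'$. By (L2) in the chart, $(g^{-s}x|g^sx)_x=O_r(1)$, independently of $B'$. Hence $(g^{si}x)$ is an $O_r(1)$-quasigeodesic. Each intermediate orbit point is within $B'$ of the preceding point of this sequence, and (L2) follows.

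For (L3), let $\|g^k\|_p\le r$ and take $q\in\Min(g)$. Since $k\tau(g)\le r$, (L2) gives $\|g^k\|_q=O_r(1)$. So $g^k$ moves each point of $[q,p]$ by at most some $r'=O_r(1)$. Let $B'=O_r(1)$ be at least $\|g\|_q$ and serve in (L3) for $r'$ in all charts. Suppose that a vertex $x$ of $[q,p]$ has $\|g\|_x\le B'+2$. By (L2), all $g^i$ with $0\le i\le k$ move $x$ by $O_r(1)$. Hence the short lift of $g^k$ is the $k$th power of that of $g$, and (L3) in the chart gives $\|g\|_x\le B'$. Induction along $[q,p]$ bounds $\|g\|_p$.

The last assertion follows from Lemma~\ref{local}(ii).
\end{proof}

We shall use this lemma, and the charts, only for finitely many absolute values of $r$. Thus one choice of $\rho$ suffices.

\subsection{The algebraic conditions}

\begin{lemma}\label{fusion}
Let $\sigma,\sigma'\colon F\to G$ be homomorphisms whose images have bounded orbits on $X_1$. If they become conjugate in $\bar G$, then they are conjugate in $G$.
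\end{lemma}

\begin{proof}
We may assume that they induce the same homomorphism $\bar\sigma$ to $\bar G$. By (F4), choose vertices of $X_1$ moved $O(1)$ by $\sigma(F)$ and by $\sigma'(F)$, and join their images by a geodesic of $\bar X$. The group $\bar\sigma(F)$ moves every vertex of this geodesic by $O(1)$. At each low vertex, short lifting gives a homomorphism $F\to G$. Its conjugacy class does not depend on the lift of the vertex, and is the same at adjacent low vertices.

It remains to compare the two ends of an excursion above height $10\rho$. Lift these ends to a single telescope. The two homomorphisms then take values in its group $\Gamma$, and they agree modulo $\widehat N\cap\Gamma=N$. Each has bounded orbits on $T_0$, so is conjugate in $\Gamma$ to a homomorphism into $V$ or $V_0$. By \eqref{ab}, these two conjugates coincide.
\end{proof}

\begin{lemma}\label{algebra}
The group $\bar G$ satisfies \textup{(U)} and \textup{(W)}.
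\end{lemma}

\begin{proof}
We treat elliptic elements first. If $g^k=h^k$ is elliptic, then by (T2) the groups $\langle g\rangle$ and $\langle h\rangle$ move a common vertex by $O(1)$. Lifting them to its chart gives $g=h$.

Let $d_0,\dots,d_4$ be as in (W). They are all conjugate; suppose they are elliptic. The abelian group $F$ which they generate has bounded orbits, so it lifts to a chart group by (F4). By Proposition~\ref{model}(ii), either $F$ lifts to a subgroup of $G$ with bounded orbits, or $F$ is conjugate into one of the groups $Q$. In the first case the lifted elements satisfy the hypothesis of (W) in $G$, by Lemma~\ref{fusion}. So $d_1=d_2$.

Assume then that $F\le Q$. We first observe that
\begin{equation}\label{rigid}
c\in Q\setminus(V\cup V_m),\quad g\in\bar G,\quad c^g\in Q\quad\Longrightarrow\quad g\in Q.
\end{equation}
Indeed, $c$ moves $\omega$ and $g\omega$ by at most $2$, so it moves all of $[\omega,g\omega]$ by $O(1)$. Proposition~\ref{model}(ii), applied in the chart at $\omega$, shows that this geodesic has length $O(1)$. Thus $g\in E$, and the same result gives $g\in Q$.

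Call a pair of elements of $Q$ \emph{mixed} if it is contained in neither $V$ nor $V_m$. The subgroup generated by a mixed pair contains an element outside $V\cup V_m$. By \eqref{rigid}, a mixed pair is conjugate in $\bar G$ to no other pair in $Q$.

Let $\theta\colon Q\to V$ be the homomorphism which is the identity on $V$ and which inverts the defining conjugation $V\to V_m$. A pair that is not mixed is conjugate to its image under $\theta$. Hence $\theta$ sends pairs that are conjugate in $\bar G$ to pairs that are conjugate in $\bar G$, and so in $G$ by Lemma~\ref{fusion}. Condition (W) in $G$ gives $\theta(d_1)=\theta(d_2)$.

Suppose that $d_1\ne d_2$. Since $\theta$ is injective on $V$ and on $V_m$, the pair $(d_1,d_2)$ is mixed. It therefore equals $(d_0,d_3)$. Then $(d_1,d_3)=(d_1,d_2)$ is mixed, and so equals $(d_2,d_4)$, a contradiction. This proves (W), and hence \eqref{W1}, for elliptic elements $d$.

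Now let $J$ be the subgroup fixing both ends of the axis of a loxodromic element. We show that $J$ is abelian. Signed translation length is a homogeneous quasimorphism $\chi\colon J\to\mathbb R$ of defect $O(1)$, and $g\in J$ moves the points of the axis by $|\chi(g)|+O(1)$. So any two commutators in $J$ commute, by (L1). Thus $J$ is metabelian, and consequently $\chi$ is a homomorphism. Its kernel is abelian by (L1) and consists of elliptic elements, so it is central by \eqref{W1}. If $\chi(J)$ is cyclic, $J$ is abelian. Otherwise $\chi(J)$ is dense, and $J$ is generated by the elements with $|\chi|\le1$, which commute by (L1).

If $g^k=h^k$ is loxodromic, then $g,h$ lie in such a group $J$. So $(g^{-1}h)^k=1$, and $g=h$ by the elliptic case. If the $d_i$ in (W) are loxodromic, they have the same pair of fixed points at infinity. An element conjugating $d_1$ to $d_2$ preserves this pair, and by (T2) it fixes both points. So it commutes with $d_1$, and $d_1=d_2$.
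\end{proof}

By Lemma~\ref{local}(i), (T1) now holds in $\bar X$ with $A=O(1)$.

\subsection{Positive words}

\begin{lemma}\label{positive}
Distinct positive words represent distinct elements of $\bar G$, and \textup{(T3)} holds in $\bar X$ with $A=O(1)$.
\end{lemma}

\begin{proof}
Let $w,w'$ be positive. By Lemma~\ref{attached}, an $X_1$-geodesic $[wo,w'o]$ is an $O(1)$-quasigeodesic of $\dot X$ at height zero. Its image in $\bar X$ is a $\rho$-local $O(1)$-quasigeodesic, and hence a global $O(1)$-quasigeodesic. If $w=w'$ in $\bar G$, then $w^{-1}w'\in\widehat N$ therefore moves $o$ by $O(1)$, and so is trivial in $G$. This proves the first assertion. The bound on Gromov products in (T3) follows from that in $X_1$ and stability of quasigeodesics.

Suppose that the last part of (T3) fails for a large $A$. Then a translate of a positive geodesic runs backwards alongside a positive geodesic, within $O(1)$, for a long distance. Passing to subwords, we obtain $g,w,w'$ such that $(w')^{-1}g$ and $gw$ move $\bar o$ by $O(1)$, while $\|w\|_{\bar o}=B+O(1)$. Here $B$ is a large absolute constant on which these bounds do not depend.

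By the first paragraph, $w$ and $w'$ move $o$ by $O(B)$ in $X_1$, so they are the short lifts of their images. Let $\tilde g$ be the short lift of $g$. Then $(w')^{-1}\tilde g$ and $\tilde gw$ move $o$ by $O(1)$ in $\dot X$, and hence in $X_1$ by (P). Now (T3) in $X_1$ bounds $\|w\|_o$ independently of $B$, a contradiction.
\end{proof}

The action on $\bar X$ is thus $t$-tame for an absolute constant $t\ge4$. Let $X'$ be $\bar X$ with its metric divided by $t$, and let $o'=\bar o$. Since $d_{X_1}\le d_X+1$, we have established all of Proposition~\ref{step} except (E).

\subsection{The Engel condition}
Let $\bar b,\bar z\in\bar G$ satisfy $\lambda_{\bar X}(\bar b_k,\bar z)\le tL$ for $1\le k\le K$. We prove that $\bar b_n=\bar z$, where
$$n=K+n_1,\qquad n_1=k(\Lambda)+m+22,$$
and $k(\cdot)$ is the function of Lemma~\ref{coning}.

By (F2) there is an absolute constant $L'$ with the following property. If one of these pairs $(\bar b_k,\bar z)$ moves a vertex $x$ by at most $s$, then it moves some vertex within $s+1$ of $x$ by at most $L'$. So we can choose vertices $x_k$, $1\le k\le K$, such that $(\bar b_k,\bar z)$ moves $x_k$ by at most $L'$ and $d(x_k,x_{k+1})\le3L'+1$.

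\emph{Case 1: some $x_k$ with $k\le K/2$ is high.} After conjugation, $\bar b_k$ and $\bar z$ lie in a group $E$, and $\lambda_M(\bar b_k,\bar z)\le L'$. We claim that $\lambda_M(\bar b_l,\bar z)\le C_1$ for $k\le l\le K$, where $C_1\ge L'$ is a suitable absolute constant.

By induction, $(\bar b_l,\bar z)$ moves a vertex $x$ of $M$ by at most $3C_1+O(1)$ in $M$. It therefore moves a vertex $x'$ within $3C_1+O(1)$ of $x$ by at most $L'$ in $\bar X$. If $x$ is high, its chart shows that $\lambda_M\le L'$.

If $x$ is low, lift it to the telescope, and lift the pair to elements of $\Gamma$ moving that lift by at most $3C_1+O(1)$. These are the short lifts, so they move a lift of $x'$ by at most $L'$ in $\dot X$. By (P) they stabilize a layer $Z$ and move a point of it by $O_{L'}(1)$. If $Z$ belongs to our telescope, this bounds $\lambda_M$. If $Z=X_1$, projection to $Y$ gives a vertex of $T_0$ moved by $O_{L'}(1)$. If $Z$ lies over another tree $Y'$, the lifted pair preserves the bounded projection of $Y'$ to $Y$, and so fixes a vertex of $T_0$.

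In every case the bound on $\lambda_M$ is independent of $C_1$. So the claim holds with $C_1$ large, provided $\rho$ is large in terms of $C_1$. If $K/2\ge K_1(m,C_1)$, then Proposition~\ref{model}(iv) gives $\bar b_K=\bar z$.

\emph{Case 2: all $x_k$ with $k\le K/2$ are low.} Lift these vertices successively to $\dot X$, keeping consecutive ones close. Let $b_1,z\in G$ be the short lifts of $\bar b_1,\bar z$ at the first of them, and put $b_{k+1}=b_kzb_k^{-1}$. By induction $b_k,z$ are the short lifts at the $k$th vertex. Thus $\lambda_{\dot X}(b_k,z)\le L'$, and so
$$\lambda_{X_1}(b_k,z)\le C_2\qquad(1\le k\le K/2),$$
where $C_2$ depends only on $m$. We require $K/2\ge k(C_2)+2$. We may assume that no $b_k$ with $1\le k\le K$ commutes with $z$.

As $b_2$ is conjugate to $z$, Lemma~\ref{coning}(ii) gives $\lambda_X(b_2,z)\le L$. So $\tau_X(z)\le L$, and $z$ is elliptic on $X_1$. Therefore $\bar z$ and its conjugate $\bar b_1$ are elliptic on $\bar X$. By (T2) all powers of $\bar b_1$ move $x_1$ by $O(1)$. Their short lifts are the powers of $b_1$, so $b_1$ is elliptic too. By Lemma~\ref{fusion}, $b_1=b_0zb_0^{-1}$ for some $b_0\in G$.

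Lemma~\ref{coning}(ii) now applies to $b_1$ and gives $\lambda_X(b_1,z)\le L$. Hence $\lambda_{X_1}(b_1,z)<\Lambda$. Apply (E) in $G$ to $(b_0,z)$. Either $b_n=z$, as required, or $\lambda_X(b_k,z)>L$ for some $1\le k\le K$. In the second case $\lambda_{X_1}(b_{k+k(\Lambda)},z)>\Lambda$. Let $l\ge1$ be least with $\lambda_{X_1}(b_l,z)\ge\Lambda$. Then $1<l\le K+k(\Lambda)$, and $(b_l,z)$ is critical because $\lambda$ at most triples at each step. By \eqref{critical}, $\bar b_{l+m+22}=\bar z$, and so $\bar b_n=\bar z$.

Choosing $K_0$ to meet the requirements of both cases completes the proof of Proposition~\ref{step}.\qed

\section{Proofs of Theorems}

We begin with Theorem~\ref{hyperbolic}. Clearly (iii) implies (ii). If $(e_k(x,y),y)\sim(x,y)$, then $e_{kl}(x,y)$ is conjugate to $x$ for every $l$, so $x$ dies in every Engel quotient. Thus (ii) implies (i).

Assume (i), and let $H$ act on a Cayley graph. Centralizers of nontrivial elements of $H$ are infinite cyclic and malnormal. So (U) holds, and commuting conjugates are equal, which gives (W). For each $r$, conditions (L2) and (L3) hold with some $B$, because balls are finite, cyclic subgroups are quasi-isometrically embedded, and nontrivial elements have finitely many roots. For (L1), suppose $g,h$ move the ends of a long geodesic by at most $r$. By (F2) the pair $(g^x,h^x)$ takes the same value at two vertices $x$ of the geodesic. So $g,h$ centralize a nontrivial element, and they commute. Lemma~\ref{local} gives (T1) and (T2) for some $A$.

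Choose $h_1,h_2$ generating nonconjugate maximal cyclic subgroups, and put $u_i=h_i^s$ with $s$ large. Distinct cosets of the subgroups $\langle h_i\rangle$ have uniformly bounded overlap, and these cosets carry $H$-invariant orientations. A reduced word in $u_1,u_2$ traces a quasigeodesic made of long segments of such cosets, so $u_1,u_2$ generate a free group of rank two. A positive word follows every coset forwards. If two translates of positive paths ran alongside one another in opposite directions for long enough, they would follow a common coset in opposite directions, which is impossible. So (T3) holds for some $A$.

Rescale the graph so that the action is $1$-tame and all elements of $S^{-1}S$ move $o$ by at most $1$. The pairs with $\lambda\le L$ fall into finitely many conjugacy classes. Choose $K\ge K_0$ greater than their number, and put $n=K+n_1$. If $\lambda(b_k,z)\le L$ for $1\le k\le K$, then $(b_k,z)\sim(b_l,z)$ for some $k<l\le K$. As $(b_kz^{-1},z)$ is not an Engel cycle, $b_k=z$. So the action is $(K,n)$-admissible.

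Iterating Proposition~\ref{step} gives epimorphisms
$$H=G_0\longrightarrow G_1\longrightarrow G_2\longrightarrow\cdots,$$
where each $G_i$ has a $(K,n)$-admissible action. Let $G$ be the direct limit. Given $b,z\in H$, the elements $z,b_1,\dots,b_K$ move the base point by at most $1\le L$ at all late stages. By (E) they satisfy $b_n=z$ there. Hence $G$ is $n$-Engel.

The elements of $S^{-1}S$ move the base point by at most $1$ at every stage, so $S$ injects into $G$. Distinctness of positive words, (U) and (W) all pass to the direct limit. Finally, let $J\le G$ be metabelian. By \eqref{W1}, abelian normal subgroups of $J$ are central. This applies first to $[J,J]$, and then to $\langle h\rangle[J,J]$ for each $h\in J$. So $J$ is abelian, and hence so is every soluble subgroup of $G$. This proves (iii).

Theorem~\ref{main} follows on taking $H$ free of rank two, since $H$ is then residually nilpotent. Note that an $n$-Engel group is $n'$-Engel for all $n'\ge n$, and that a free semigroup of rank two satisfies no identity.

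For Corollary~\ref{kazhdan}, take a cocompact lattice in $\mathrm{Sp}(2,1)$. It is hyperbolic and has property (T); see \cite{BHV}. Being finitely generated and linear in characteristic zero, it has a torsion-free subgroup $H$ of finite index which is residually a finite $p$-group for some prime $p$. By Theorem~\ref{hyperbolic}, $H$ has an infinite $n$-Engel quotient $G$, and $G$ has property (T). Finitely generated residually finite $n$-Engel groups are nilpotent \cite{wilson}, so the largest residually finite quotient of $G$ is finite. Its kernel is an infinite finitely generated group with property (T) and with no proper subgroup of finite index. Any simple quotient of that kernel is as required.

\section{Comments}

We have not estimated the least $n$ in Theorem~\ref{main}, and the arguments by limit trees give no explicit value. By \cite{traustason} it is at least $5$. Whether $5$-Engel groups satisfy a semigroup identity is not decided here.

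A free semigroup of rank two contains one of countably infinite rank. So for large $n$ the free generators of a relatively free $n$-Engel group, of any rank, generate a free semigroup. In particular the two-generator such group has exponential growth. Corollary~\ref{kazhdan} shows that those of sufficiently large rank are nonamenable; we have not proved this in rank two.

\begin{thebibliography}{99}

\bibitem{armstrong} M.~A.~Armstrong, \emph{On the fundamental group of an orbit space}, Proc. Cambridge Philos. Soc. \textbf{61} (1965), 639--646.

\bibitem{BHV} B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992), 85--101; addendum and correction, \textbf{43} (1996), 783--788.

\bibitem{BH} M.~R.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

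\bibitem{BM} R.~G.~Burns and Yu.~Medvedev, \emph{A note on Engel groups and local nilpotence}, J. Austral. Math. Soc. Ser. A \textbf{64} (1998), 92--100.

\bibitem{C1} R.~Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. \textbf{24} (2014), 251--345; arXiv:1302.6933.

\bibitem{C2} R.~Coulon, \emph{Partial periodic quotients of groups acting on a hyperbolic space}, Ann. Inst. Fourier \textbf{66} (2016), 1773--1857; arXiv:1311.0855.

\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem{DG} T.~Delzant and M.~Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. \textbf{1} (2008), 804--836.

\bibitem{finogenova} O.~B.~Finogenova, \emph{Varieties satisfying semigroup identities: algebras over a finite field and rings}, Internat. J. Algebra Comput. \textbf{26} (2016).

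\bibitem{HV} G.~Havas and M.~R.~Vaughan-Lee, \emph{$4$-Engel groups are locally nilpotent}, Internat. J. Algebra Comput. \textbf{15} (2005), 649--682.

\bibitem{IO} S.~V.~Ivanov and A.~Yu.~Olshanskii, \emph{Hyperbolic groups and their quotients of bounded exponents}, Trans. Amer. Math. Soc. \textbf{348} (1996), 2091--2138.

\bibitem{KR} I.~Kapovich and K.~Rafi, \emph{On hyperbolicity of free splitting and free factor complexes}, Groups Geom. Dyn. \textbf{8} (2014), 391--414.

\bibitem{KS} M.~Kapovich and P.~Sardar, \emph{Trees of hyperbolic spaces}, Amer. Math. Soc., 2024; arXiv:2202.09526.

\bibitem{kourovka} E.~I.~Khukhro and V.~D.~Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, 21st ed., Novosibirsk, 2026; arXiv:1401.0300.

\bibitem{KimR} Y.~Kim and A.~H.~Rhemtulla, \emph{On locally graded groups}, Groups---Korea '94, de Gruyter, 1995, 189--197.

\bibitem{malcev} A.~I.~Mal'cev, \emph{Nilpotent semigroups}, Uchen. Zap. Ivanov. Gos. Ped. Inst. \textbf{4} (1953), 107--111.

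\bibitem{NT} B.~H.~Neumann and T.~Taylor, \emph{Subsemigroups of nilpotent groups}, Proc. Roy. Soc. London Ser. A \textbf{274} (1963), 1--4.

\bibitem{RW} D.~M.~Riley and M.~C.~Wilson, \emph{Associative algebras satisfying a semigroup identity}, Glasgow Math. J. \textbf{41} (1999), 453--462.

\bibitem{shirshov} A.~I.~Shirshov, \emph{On certain near-Engel groups}, Algebra i Logika \textbf{2} (1963), no.~5, 5--18.

\bibitem{traustason} G.~Traustason, \emph{Semigroup identities in $4$-Engel groups}, J. Group Theory \textbf{2} (1999), 39--46.

\bibitem{wilson} J.~S.~Wilson, \emph{Two-generator conditions for residually finite groups}, Bull. London Math. Soc. \textbf{23} (1991), 239--248.

\end{thebibliography}
\end{document}
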